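\documentclass[twoside,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sm}{\mathfrak{S}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{df}{Definition}
\newtheorem{thm}[df]{Theorem}
\newtheorem{cor}[df]{Corollary}
\newtheorem{lem}[df]{Lemma}
\newtheorem{prop}[df]{Proposition}
\newtheorem{quest}{Question}

\begin{document}

\title[Smooth 4-manifolds with prescribed homeomorphism type]{On recognizing smooth 4-manifolds with prescribed homeomorphism type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the smooth structures on a closed topological 4-manifold cannot in general be told apart by an algorithm. There is a closed symplectic 4-manifold $X$ for which it is undecidable whether a symplectic manifold homeomorphic to $X$ is diffeomorphic to $X$. The fundamental group of $X$ is residually finite and has solvable word problem. We deduce a similar statement for links of 2-spheres in a simply connected 4-manifold.
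\end{abstract}

\maketitle

\section{Introduction}

Fix a closed smooth 4-manifold $X$ and write $\Sm(X)$ for the class of smooth 4-manifolds homeomorphic to $X$. The smooth and PL categories agree in this dimension, so a member of $\Sm(X)$ can be given to a computer as a finite triangulation. The class $\Sm(X)$ often contains infinitely many diffeomorphism types; see for example \cite{FS}.

This article concerns the question of whether these types can be classified by an algorithm. Markov \cite{Markov} proved that 4-manifolds as a whole cannot be. His manifolds differ from one another in their fundamental groups, however, and his theorem says nothing about the part of the classification which is peculiar to dimension four. It leaves open the possibility that the diffeomorphism type can be determined once the homeomorphism type is known.

Our main result rules this out.

\medskip

\noindent{\bf Corollary \ref{undec}.} {\em There is a closed symplectic 4-manifold $X$ such that no algorithm decides whether a given member of $\Sm(X)$ is diffeomorphic to $X$. This remains true if the given manifold is known to be irreducible and to admit a minimal symplectic structure.}

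\medskip

Nothing of the kind can happen in another dimension. A closed topological manifold of dimension $n\ne4$ has finitely many PL structures up to isomorphism (see \cite{KS}). One can therefore identify a given triangulation by searching simultaneously for a PL homeomorphism to each member of a finite list.

The corollary follows from a construction which converts membership in a subgroup into a question about smooth structures. Let $F_2$ be the free group of rank two. (Theorem \ref{main} gives the full statement.)

\medskip

\noindent{\bf Theorem.} {\em For every finitely generated subgroup $H\subset F_2\times F_2$ there is a computable family of mutually homeomorphic closed symplectic 4-manifolds $X_w$, $w\in F_2\times F_2$, such that $X_w$ is diffeomorphic to $X_1$ if and only if $w\in H$.}

\medskip

Recent work on Markov's theorem has concentrated on making the unrecognizable manifold small. Gordon \cite{Gordon} treated $\#_{12}(S^2\times S^2)$, Tancer \cite{Tancer} treated $\#_9(S^2\times S^2)$, and further improvements are due to Kegel, Li and Ren \cite{KLR}. An exposition of the method is given in \cite{FHK}. In these arguments the undecidable question is whether a fundamental group is trivial, so the negative instances are not homotopy equivalent to the model. In the positive direction, the homeomorphism problem for closed simply connected 4-manifolds is solvable \cite{Bastl}, and Nabutovsky and Weinberger \cite{NW} showed that in dimensions at least five a simply connected manifold can be recognized among simply connected manifolds. We know of no earlier proof that the diffeomorphism problem is undecidable within one homeomorphism type of closed manifolds.

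Our starting point is an idea of Baldridge and Kirk \cite{BK}. They replaced the product in Gompf's construction \cite{Gompf} by a fibered manifold, whose monodromy carries group-theoretic information at no cost in Euler characteristic, and then removed the unwanted generators by summing with copies of the elliptic surface $E(1)$. The resulting symplectic manifolds have Euler characteristic and signature independent of the lengths of the relators. We arrange that the whole homeomorphism type is independent of the input word. The subgroup $H$ is stored in the monodromy of a surface bundle, and sixteen copies of $E(1)$ are attached once and for all. The word $w$ only determines the position of one torus, along which we sum with the product of a circle and a fibered 3-manifold. This last operation is the knot surgery of Fintushel and Stern \cite{FS}.

Two other ideas are borrowed. On the algebraic side we use Mihailova's subgroups \cite{Mih} and the passage from an undecidable orbit problem to an undecidable conjugacy problem in a semidirect product. This passage is due to Miller \cite{Miller}, and for subgroups of $GL_4(\ZZ)$ to Bogopolski, Martino and Ventura \cite{BMV}. On the geometric side we use Seiberg--Witten invariants of finite covers, as in \cite{KMT} and \cite{FS2}. The new step is to use all finite covers together to control the action of a diffeomorphism on $\pi_2$. In this way the smooth structure remembers the conjugacy class of a cyclic subgroup of $\pi_1$ itself, and not only its images in finite groups.

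\medskip

Here is the plan. Section 2 collects the results we quote and some easy consequences of them. In Section 3 we build the manifolds $X_w$, show that they are homeomorphic, and construct the diffeomorphisms for $w\in H$. Section 4 shows that no diffeomorphism exists when $w\notin H$. Section 5 has applications to computable invariants and to links of spheres. The last section discusses the simply connected case, which we do not settle.

\section{Some tools}

All manifolds are oriented. Let $T$ be an embedded torus with trivialized normal bundle in the interior of a 4-manifold $X$. We use two operations along $T$.

The first is the sum of $X$ with $E(1)$ along $T$ and a regular fiber. The complement of the fiber is simply connected, so this divides $\pi_1X$ by the normal closure of the image of $\pi_1T$. It lowers the signature by $8$.

The second is knot surgery. Let $K\subset S^3$ be a knot with exterior $E_K$. Then $X_K$ is obtained by replacing $T\times D^2$ with $E_K\times S^1$. The meridian of $K$ and the circle factor are glued to push-offs of a basis of curves on $T$, and the longitude of $K$ is glued to $\partial D^2$. The degree one map from $E_K$ to a solid torus induces a {\em collapsing map} $q:X_K\to X$. It is the identity outside $E_K\times S^1$ and induces an isomorphism on homology.

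If $X$ and $T$ are symplectic, the first operation gives a symplectic manifold \cite{Gompf}. So does the second when $K$ is fibered \cite{FS}. Indeed, it is then a symplectic sum with the product of $S^1$ and the zero surgery on $K$, which carries Thurston's symplectic form \cite{Thurston}. We will produce symplectic tori with the following form of \cite[Lemma 1.6]{Gompf}.

\begin{lem}\label{perturb}
Let $T_1,\dots,T_n$ be disjoint oriented Lagrangian tori in a closed symplectic 4-manifold $(X,\omega)$. If some class in $H^2(X;\RR)$ is positive on every $T_i$, then a small perturbation of $\omega$ makes every $T_i$ symplectic.
\end{lem}

\begin{proof}
Represent the class by a closed form $\theta$. Its restriction to $T_i$ differs from a positive area form by an exact form. Extend primitives of these exact forms to disjoint neighborhoods of the tori, and use them to correct $\theta$ so that it is an area form on each $T_i$. Now take $\omega+\epsilon\theta$.
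\end{proof}

Our homeomorphisms come from Boyer's extension of Freedman's theorem. The following is a special case of \cite[Theorem 0.7 and Proposition 0.8]{Boyer}.

\begin{thm}[Boyer]\label{boyer}
Let $V$ and $V'$ be compact, simply connected, smooth 4-manifolds with the same connected boundary. Suppose that some homotopy equivalence $V'\to V$ is the identity on the boundary. If $V$ is spin, suppose also that $V\cup_\partial -V'$ is spin. Then the identity of the boundary extends to a homeomorphism $V'\to V$. \qed
\end{thm}

\begin{lem}\label{local}
Let $N$ be a compact simply connected smooth 4-manifold with connected boundary, and let $N_K$ be a knot surgery on $N$ which is again simply connected. Then $q:N_K\to N$ is a homotopy equivalence, and $N_K$ is homeomorphic to $N$ relative to the boundary.
\end{lem}

\begin{proof}
The first statement is Whitehead's theorem. A spin structure on $\partial E_K$ extends over $E_K$ exactly when it is the bounding structure on the longitude. Hence the same spin structures on the 3-torus extend over $E_K\times S^1$ and over $T\times D^2$. If $N$ is spin, it follows that $N\cup_\partial-N_K$ is spin. Apply Theorem \ref{boyer}.
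\end{proof}

\bigskip

Next let $X$ be a closed smooth 4-manifold with $b^+(X)>1$, and put $L(X)=H_2(X;\ZZ)/\text{torsion}$. We write $t^v$ for the element of the group ring $\ZZ[L(X)]$ corresponding to $v\in L(X)$. The Seiberg--Witten invariants give a Laurent polynomial
$$\sw(X)=\sum_{\mathfrak s}SW_X(\mathfrak s)\,t^{PD(c_1(\mathfrak s))}\in\ZZ[L(X)].$$
Up to sign it is preserved by orientation-preserving diffeomorphisms. We write $\doteq$ for equality up to a unit, and $\Delta_K$ for the Alexander polynomial.

\begin{thm}\label{swfacts} Let $X$ be closed with $b^+(X)>1$.
\begin{enumerate}
\item If $X$ is symplectic, then $\sw(X)\neq0$.
\item If $X$ is symplectic, $t^\kappa$ occurs in $\sw(X)$, and $y$ is represented by a connected embedded surface of genus $g\ge1$, then $|\kappa\cdot y|+y\cdot y\le 2g-2$.
\item If $X_K$ is a knot surgery along a torus $T$ with $[T]\ne0$ in $L(X)$, then $q_*\sw(X_K)\doteq\sw(X)\,\Delta_K(t^{2[T]})$. \qed
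\end{enumerate}
\end{thm}

The first statement is due to Taubes \cite{T1,T2}: the canonical spin$^c$ structure has invariant $\pm1$, and no other spin$^c$ structure with nonzero invariant has the same real Chern class. The second is the adjunction inequality \cite{KM,OS}, which applies because $X$ has simple type \cite{T3}. The third is the formula of Fintushel and Stern \cite{FS}. Without hypotheses on the fundamental group it follows from Taubes' product formula along 3-tori \cite{T4} and the theorem of Meng and Taubes \cite{MT}.

We will use only the torus knots $K_p=T(2,p)$ with $p$ an odd prime. They are fibered, and
\begin{equation}\label{cyclo}
\Delta_{K_p}(t^2)\doteq\Phi_{2p}(t^2)=\Phi_{4p}(t),
\end{equation}
where $\Phi_n$ is the $n$th cyclotomic polynomial. This polynomial is irreducible of degree $2(p-1)$.

\bigskip

Finally we need an action of $\Gamma=F_2\times F_2$ on a surface. Let $S$ be a closed surface of genus two, let $D\subset S$ be a disc, and let $S_1,S_2\subset S-D$ be disjoint one-holed tori.

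\begin{lem}\label{action}
There is an action of $\Gamma$ on $S$, supported in $S_1\cup S_2$ and preserving an area form, and a primitive class $v\in H_1(S;\ZZ)$, such that $wv=\pm v$ only when $w=1$.
\end{lem}

\begin{proof}
The matrices
$$A=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\2&1\end{pmatrix}$$
freely generate a group whose elements have diagonal entries congruent to $1$ mod $4$ and even off-diagonal entries. An element of this group which takes the first basis vector $e_1$ to $\pm e_1$ is therefore a power of $A$. The elements $B$ and $ABA^{-1}$ generate a free group of rank two. It contains no nontrivial power of $A$, as one sees from the exponent sum of $A$.

Realize $B$ and $ABA^{-1}$ on each $S_i$ by powers of area-preserving Dehn twists. This gives two actions of $F_2$ with disjoint supports, hence an action of $\Gamma$. Take $v=(e_1,e_1)\in H_1(S_1)\oplus H_1(S_2)$.
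\end{proof}

\section{A family of homeomorphic symplectic manifolds}

We now state the theorem in full.

\begin{thm}\label{main}
Let $H\subset\Gamma=F_2\times F_2$ be a finitely generated subgroup. There are closed, irreducible, minimal symplectic 4-manifolds $X_w$, $w\in\Gamma$, with the following properties.
\begin{enumerate}
\item An algorithm produces a triangulation of $X_w$ from a word representing $w$.
\item All the $X_w$ are homeomorphic. Their fundamental group is that of an aspherical surface bundle over a surface, and is residually finite.
\item If $w\in H$, then $X_w$ is diffeomorphic to $X_1$.
\item If $w\notin H$, then $X_w$ is not diffeomorphic to $X_1$.
\end{enumerate}
\end{thm}

Mihailova \cite{Mih} found a finitely generated subgroup of $F_2\times F_2$ for which membership is undecidable. Taking this subgroup for $H$ and setting $X=X_1$ gives:

\begin{cor}\label{undec}
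There is a closed symplectic 4-manifold $X$ such that no algorithm decides whether a given member of $\Sm(X)$ is diffeomorphic to $X$. This remains true if the given manifold is known to be irreducible and to admit a minimal symplectic structure. \qed
\end{cor}

Since $\pi_1X$ is finitely presented and residually finite, its word problem is solvable. The rest of this section gives the construction and proves everything in Theorem \ref{main} except (4).

\subsection{The fiber}

Replace three disjoint discs in the interior of $D\subset S$ by one-holed tori $J_1,J_2,J_3$. This turns $S$ into a surface $\Sigma$ of genus five, and $D$ into a subsurface $D^+$ of genus three. The group $\Gamma$ acts on $\Sigma$, preserving an area form and fixing $D^+$ pointwise. Choose oriented simple closed curves $a_i,b_i\subset J_i$ meeting transversely in one point. Collapsing $D^+$ to a point identifies $\pi_1(\Sigma/D^+)$ with $\pi=\pi_1S$.

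Call an embedded arc in $\Sigma-J_3$ {\em admissible} if it runs from the left side of $a_1$ to the left side of $a_2$ and otherwise misses $a_1\cup a_2$. For such an arc $\tau$, let $P(\tau)\subset\Sigma-J_3$ be a regular neighborhood of $a_1\cup\tau\cup a_2$. This is a pair of pants. Two of its boundary curves are parallel copies $a_1',a_2'$ of $a_1,a_2$, which we take to be the same for all $\tau$. Denote the third by $k(\tau)$, oriented so that
\begin{equation}\label{pants}
\partial P(\tau)=a_1'+a_2'-k(\tau).
\end{equation}

An admissible arc becomes a loop in $\Sigma/D^+$. Fix an admissible arc $\beta\subset D^+$, and an admissible arc $\alpha$ whose loop has the homology class $v$ of Lemma \ref{action}. The arc $\alpha$ exists because $v$ is represented by a simple closed curve on $S$, which we may suppose crosses $D$ once. For $w\in\Gamma$ the arc $w\alpha$ is admissible, and we take $P(w\alpha)=wP(\alpha)$. Let
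$$\gamma_w\in\pi$$
be the class of the loop defined by $w\alpha$. Its homology class is $wv$.

\subsection{The manifold $W$}

Let $h_1,\dots,h_r$ generate $H$, with $r\ge1$. Let $B_0$ be a closed surface of genus $r$, with standard generators $\xi_j,\zeta_j$ for its fundamental group. Let $M\to B_0$ be the flat $\Sigma$-bundle with holonomy $\xi_j\mapsto1$, $\zeta_j\mapsto h_j$. Trivialize $M$ as a flat bundle over a disc in $B_0$, and choose two smaller disjoint discs $O,O'$ inside it. Set
$$M^0=M-\Sigma\times\operatorname{int}(O\cup O').$$
Let $R$ be a one-holed torus, and form $E$ by gluing a copy of $\Sigma\times R$ to each boundary component of $M^0$.

Thus $E$ is a flat bundle with area-preserving holonomy over a surface of genus $r+2$. The sum of the area forms of the fiber and the base is a symplectic form on $E$. In each copy of $\Sigma\times R$ the product of a curve in $\Sigma$ with a curve in $R$ is Lagrangian. The bundle extends over a handlebody, so $\sigma(E)=0$.

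Choose simple closed curves $\delta,\eta\subset R$ meeting once. Let $\delta\times[0,6]$ be an annular neighborhood of $\delta$, and write $\delta_s=\delta\times\{s\}$. Let $\eta_1,\eta_2$ be disjoint parallel copies of $\eta$. The eight tori
\begin{equation}\label{eight}
a_i\times\delta_1,\quad a_i\times\delta_3,\quad b_i\times\delta_5\quad(i=1,2),\qquad a_3\times\eta_1,\quad b_3\times\eta_2
\end{equation}
are pairwise disjoint and lie in $D^+\times R$. Let $Z$ be the sum of $\Sigma\times R$ with eight copies of $E(1)$ along them, formed using thin neighborhoods. Let $Z^+\subset Z$ be the part which comes from $D^+\times R$. The curves on the tori (\ref{eight}) normally generate $\pi_1(D^+\times R)$, so $Z^+$ is simply connected. Define
$$W=M^0\cup Z\cup Z',$$
where $Z'$ is a second copy of $Z$. In other words, $W$ is the sum of $E$ with sixteen copies of $E(1)$. In particular $\sigma(W)=-128$.

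Write $G=\pi_1W$. A point of $D^+$ gives a section of $E$, so $\pi_1E$ is a semidirect product. The sums kill the curves $a_i,b_i$, which turns $\pi_1\Sigma$ into $\pi$. They also kill the two copies of $\delta$ and $\eta$, which have trivial holonomy. Hence
\begin{equation}\label{group}
G=\pi\rtimes\pi_1B_0
\end{equation}
is the fundamental group of the $S$-bundle over $B_0$ with the same holonomy as $M$. We record three consequences.
\begin{enumerate}
\item[(G1)] Conjugation by any element of $G$ acts on $H_1(\pi)=H_1(S)$ as an element of $H$.
\item[(G2)] $G$ is residually finite. Indeed, by Mal'cev's theorem \cite{Malcev} this holds for every split extension of a finitely generated residually finite group by a residually finite group.
\item[(G3)] $\pi_2W$ is a finitely generated $\ZZ G$-module. Indeed, $G$ has a finite classifying space, so by Schanuel's lemma the cellular 2-cycles of the universal cover $\widetilde W$ form a finitely generated module.
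\end{enumerate}

\subsection{The manifolds $X_w$}

Fix four distinct odd primes $p_1,\dots,p_4$. They must exceed a bound which depends only on $W$ and is specified after Lemma \ref{bound}. Consider the four disjoint tori
\begin{align*}
T_1&=k(\beta)\times\delta_2\subset Z, & T_2&=k(w\alpha)\times\delta_4\subset Z,\\
T_3&=k(\beta)\times\delta_2\subset Z', & T_4&=k(\alpha)\times\delta_4\subset Z'.
\end{align*}
They miss the tori (\ref{eight}), and only $T_2$ depends on $w$. Define $X_w$ by performing knot surgery on $W$ along each $T_i$ with the knot $K_{p_i}$. We use the product framings, and glue the meridian of the knot to the curve $k$ and the circle factor to $\delta$. Let $q_w:X_w\to W$ be the collapsing map.

\begin{lem}\label{symp}
The manifolds $W$ and $X_w$ admit minimal symplectic structures.
\end{lem}

\begin{proof}
The sixteen summing tori and the four $T_i$ are disjoint Lagrangian tori in $E$. The summing tori represent twelve distinct homology classes. These are linearly independent, as one sees by intersecting with the dual product tori. By (\ref{pants}) each $[T_i]$ is the sum of two of these classes. Lemma \ref{perturb} therefore makes all twenty tori symplectic, and all the sums can be formed symplectically.

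By Usher's theorem \cite{Usher}, a symplectic sum along tori is minimal if neither summand has an exceptional sphere disjoint from its torus and neither is an $S^2$-bundle with its torus as a section. The manifold $E$ and the summands coming from the knots are aspherical, and every exceptional sphere in $E(1)$ meets the fiber. Minimality follows one sum at a time.
\end{proof}

\begin{prop}\label{homeo}
Each $T_i$ lies in a simply connected codimension zero submanifold of $W$, and $q_w$ is a homotopy equivalence. There is a homeomorphism $X_w\to W$ which is the identity on $M^0$.
\end{prop}

\begin{proof}
Consider $T_2$. Let $P$ be a slight enlargement of $P(w\alpha)$ and let $I$ be a slight enlargement of $[3,4]$. Among our twenty tori, the product $P\times\delta\times I$ contains $a_1\times\delta_3$, $a_2\times\delta_3$ and $T_2$, and misses the rest. Let $N\subset W$ be its sum with the two corresponding copies of $E(1)$. The boundary of $N$ is connected. Since $a_1,a_2,\delta$ generate the fundamental group of the product, $N$ is simply connected.

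Let $N_K$ be the result of the knot surgery along $T_2$. For the same reason as before, the part of $N$ lying below a level slightly less than $4$ is simply connected. This part misses $T_2$ and contains a parallel copy of it. Therefore the meridian of the knot and the circle factor are trivial in $\pi_1N_K$. These normally generate $\pi_1(E_K\times S^1)$, so that whole group has trivial image. In particular the longitude, which is glued to the meridian of $T_2$, is trivial. The meridian of $T_2$ normally generates $\pi_1(N-T_2)$, and so $N_K$ is simply connected.

Thus Lemma \ref{local} applies to $N$. The same argument applies to $T_4$, and to $T_1$ and $T_3$ with $[1,2]$ in place of $[3,4]$. The four submanifolds so obtained are disjoint. Extend the four homotopy equivalences, and the four homeomorphisms, by the identity.
\end{proof}

This proves (2). A minimal symplectic 4-manifold with residually finite fundamental group is irreducible \cite{HK}, so the $X_w$ are irreducible.

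Let $Z_w$ denote $Z$ after the surgeries on $T_1$ and $T_2$, and let $Q$ denote $M^0\cup Z'$ after those on $T_3$ and $T_4$. Then $X_w=Q\cup Z_w$, and $Q$ does not depend on $w$. The map $w\times\id$ of $\Sigma\times R$ is the identity on $D^+\times R$ and takes $k(\alpha)\times\delta_4$ to $k(w\alpha)\times\delta_4$, respecting the framings. It therefore induces a diffeomorphism
\begin{equation}\label{block}
Z_1\longrightarrow Z_w
\end{equation}
equal to $w\times\id$ near the boundary $\Sigma\times S^1$.

\begin{proof}[Proof of Theorem \ref{main}, parts (1) and (3)]
By (\ref{block}), $X_w$ is obtained by gluing the fixed manifolds $Z_1$ and $Q$ by $w\times\id$. Fix a smooth triangulation of $\Sigma\times S^1$. Extend it over $Q$ and over $Z_1$. Extend it also, from both ends, over the mapping cylinder of $s\times\id$ for each of the eight standard generators and inverse generators $s$ of $\Gamma$. Given a word for $w$, stack the corresponding cylinders between $Q$ and $Z_1$. This proves (1).

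Now let $w\in H$. There is a loop in $B_0-O'$, based in $O$, whose holonomy is $w$. Choose an isotopy of $B_0$ which is stationary near $O'$, drags $O$ around this loop, and returns a neighborhood of $O$ to itself pointwise. Lift it to $M$ using the flat connection. The final map $\Theta:M\to M$ of the lifted isotopy equals $w\times\id$ near $\Sigma\times O$ and is the identity near $\Sigma\times O'$. Its restriction to $M^0$ extends by the identity over the rest of $Q$, and by (\ref{block}) over $Z_1$. The result is a diffeomorphism $X_1\to X_w$.
\end{proof}

\section{Obstructions from finite covers}

In this section we prove part (4) of Theorem \ref{main}. We first locate the tori $T_i$ in $\pi_2W$, and then show that a diffeomorphism must respect their positions.

Put $\Pi=H_2(\widetilde W;\ZZ)=\pi_2W$. The equivariant intersection form
$$\lambda:\Pi\times\Pi\to\ZZ G,\qquad\lambda(x,y)=\sum_{g\in G}(x\cdot gy)\,g,$$
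is $\ZZ G$-linear in the first variable. For a normal subgroup $U\subset G$ of finite index let $W_U=\widetilde W/U$, and write $\bar x$ for the image of $x\in\Pi$ in $L(W_U)$. The image of $\lambda(x,y)$ in $\ZZ[G/U]$ is
\begin{equation}\label{reduce}
\sum_{g\in G/U}(\bar x\cdot g\bar y)\,g.
\end{equation}
In particular it depends only on $\bar x$ and $\bar y$.

\begin{lem}\label{classes}
There are classes $x_i,y_i\in\Pi$, $1\le i\le4$, with $\lambda(x_i,y_i)=1$ and $\lambda(x_i,y_j)=0$ for $i\ne j$, such that suitable lifts of $T_1,\dots,T_4$ represent
$$z_1^w=x_1+x_2,\qquad z_2^w=x_1+\gamma_wx_2,\qquad z_3^w=x_3+x_4,\qquad z_4^w=x_3+\gamma_1x_4.$$
\end{lem}

\begin{proof}
Put the base point in the simply connected submanifold $Z^+$, and let $\widetilde Z^+\subset\widetilde W$ be its preferred lift. The translates of $\widetilde Z^+$ are pairwise disjoint. For $i=1,2$ let $x_i$ be the class of the lift of $a_i'\times\delta_2$ to $\widetilde Z^+$. The product $a_i'\times\delta\times[2,4]$ misses the tori (\ref{eight}), so the lift of $a_i'\times\delta_4$ also represents $x_i$.

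Let $b_i'$ be a parallel copy of $b_i$. The torus $b_i'\times\eta$ meets each of $a_i\times\delta_1$ and $a_i\times\delta_3$ once, and misses the other tori in (\ref{eight}). The sums puncture it twice. Cap off the two punctures by surfaces in the corresponding fiber complements in $E(1)$. We obtain a closed surface in $Z^+$ which meets $a_i'\times\delta_2$ once and misses $a_{3-i}'\times\delta_2$. Let $y_i$ be the class of its lift to $\widetilde Z^+$, suitably oriented.

Define $x_3,x_4,y_3,y_4$ in the same way from $Z'$. Here we use the lift reached from $\widetilde Z^+$ along a path which, in $M^0$, is horizontal, has fiber coordinate in $D^+$, and lies over the disc on which $M$ was trivialized. The stated values of $\lambda$ follow.

The 3-manifold $P(w\alpha)\times\delta_4$ lies in $Z$, and its fundamental group has trivial image in $G$. Lift it so that its boundary component $a_1'\times\delta_4$ lies in $\widetilde Z^+$. By the definition of $\gamma_w$, the component $a_2'\times\delta_4$ then lies in $\gamma_w\widetilde Z^+$. By (\ref{pants}) the remaining component, a lift of $T_2$, represents $x_1+\gamma_wx_2$. The other three tori are treated in the same way, noting that $\beta$ defines the trivial loop.
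\end{proof}

For each $i$, one of $y_1,y_3$ is a class $y$ with $\lambda(z_i^w,y)=1$. By (\ref{reduce}), the class $\bar z_i^w$ is then primitive in $L(W_U)$ for every $U$. The images of $x_1,x_2,y_1,y_2$ in $L(W)$ span a nondegenerate sublattice of rank four on which the first two span an isotropic plane. Hence $b^+(W)\ge2$, and the same holds for every finite cover.

Let $X_{w,U}$ be the cover of $X_w$ corresponding to $U$. It is obtained from $W_U$ by knot surgery along all lifts of the four tori. Identify $L(X_{w,U})$ with $L(W_U)$ by the lift of $q_w$. Theorem \ref{swfacts}(3) and Equation (\ref{cyclo}) give
\begin{equation}\label{product}
\sw(X_{w,U})\doteq\sw(W_U)\prod_{i=1}^4\ \prod_{g\in G/U}\Phi_{4p_i}\big(t^{g\bar z_i^w}\big).
\end{equation}
We do not know the first factor. The following estimate, which is uniform in $U$, is all we need from it.

\begin{lem}\label{bound}
There is a constant $C$, depending only on $W$, with the following property. Let $U\subset G$ be a normal subgroup of finite index, and let $u\in L(W_U)$ have nonzero intersection with $\bar y$ for some $y\in\Pi$. If $p$ is an odd prime greater than $C+1$, then $\Phi_{4p}(t^u)$ does not divide $\sw(W_U)$.
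\end{lem}

\begin{proof}
By (G3) we can choose finitely many generically immersed spheres in $W$ which generate $\Pi$. A lift of one of them to $W_U$ is an immersed sphere with the same normal Euler number and no more double points. Resolve the double points and add a trivial handle. This gives a connected embedded surface of positive genus, whose genus and self-intersection are bounded independently of $U$.

The manifold $W_U$ is symplectic. By Theorem \ref{swfacts}(2) there is therefore a constant $C$, independent of $U$, such that $|\kappa\cdot s|\le C$ whenever $s$ is the class of such a lift and $t^\kappa$ occurs in $\sw(W_U)$.

The lifts generate the image of $\Pi$, so one of them satisfies $u\cdot s\ne0$. Define the width of a nonzero Laurent polynomial to be the difference between the largest and smallest values of $\kappa\cdot s$ over its monomials $t^\kappa$. Width is additive under multiplication. The polynomial $\sw(W_U)$ is nonzero and has width at most $2C$, whereas $\Phi_{4p}(t^u)$ has width $2(p-1)|u\cdot s|>2C$.
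\end{proof}

From now on the primes $p_1,\dots,p_4$ are taken to be greater than $C+1$.

Suppose that $f:X_w\to X_1$ is a diffeomorphism. It preserves orientation, since both manifolds have signature $-128$. Through $q_w$ and $q_1$ it determines a self homotopy equivalence of $W$. A lift of this to $\widetilde W$ gives an automorphism $\varphi$ of $G$ and an additive automorphism $\Psi$ of $\Pi$ with
\begin{equation}\label{isom}
\Psi(gx)=\varphi(g)\Psi(x),\qquad\lambda(\Psi x,\Psi y)=\varphi(\lambda(x,y)).
\end{equation}

\begin{prop}\label{rigid}
For $i=1,\dots,4$ there are a sign $\epsilon_i$ and an element $g_i\in G$ such that
$$\lambda(\Psi z_i^w,y)=\epsilon_ig_i\,\lambda(z_i^1,y)\qquad\text{for all }y\in\Pi.$$
\end{prop}

\begin{proof}
Fix $i$ and a normal subgroup $U$ of finite index. Let $u\in L(W_U)$ be the image of $\Psi z_i^w$. By (\ref{reduce}) and (\ref{isom}), $u$ has intersection number $1$ with the image of $\Psi y_1$ or of $\Psi y_3$. In particular $u$ is primitive, and so $\Phi_{4p_i}(t^u)$ is a prime element of the unique factorization domain $\ZZ[L(W_U)]$.

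The map $f$ lifts to a diffeomorphism $X_{w,\varphi^{-1}(U)}\to X_{1,U}$. Equation (\ref{product}) for the source shows that $\Phi_{4p_i}(t^u)$ divides $\sw(X_{1,U})$. It does not divide $\sw(W_U)$, by Lemma \ref{bound}. Equation (\ref{product}) for the target now shows that
$$\Phi_{4p_i}(t^u)\doteq\Phi_{4p_j}\big(t^{g\bar z_j^1}\big)$$
for some $j$ and some $g\in G/U$. Comparing the extreme monomials gives $(p_i-1)u=\pm(p_j-1)g\bar z_j^1$. Both $u$ and $g\bar z_j^1$ are primitive, so $p_i=p_j$ and $i=j$. Thus
$$u=\epsilon_Ug_U\bar z_i^1$$
for a sign $\epsilon_U$ and an element $g_U\in G/U$. By (\ref{reduce}),
\begin{equation}\label{modU}
\lambda(\Psi z_i^w,y)=\epsilon_Ug_U\,\lambda(z_i^1,y)\quad\text{in }\ZZ[G/U],\qquad\text{for all }y\in\Pi.
\end{equation}

It remains to see that the $\epsilon_Ug_U$ come from a single element of $\pm G$. Choose $y_0\in\Pi$ with $\lambda(z_i^1,y_0)=1$, and set $\ell=\lambda(\Psi z_i^w,y_0)\in\ZZ G$. By (\ref{modU}) the image of $\ell$ in $\ZZ[G/U]$ is $\epsilon_Ug_U$ for every $U$. By (G2) the finite support of $\ell$ injects into some $G/U$. Hence $\ell=\epsilon_ig_i$ for a sign $\epsilon_i$ and some $g_i\in G$. Now (\ref{modU}) says that the two sides of the desired equation agree in $\ZZ[G/U]$ for every $U$. Using (G2) again, they are equal.
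\end{proof}

\begin{lem}\label{conj}
Each of $\varphi(\gamma_w)$ and $\varphi(\gamma_1)$ is conjugate in $G$ to a power of $\gamma_1$.
\end{lem}

\begin{proof}
Let $y=y_1-y_2$. By Lemma \ref{classes},
$$\lambda(z_1^w,y)=0,\qquad\lambda(z_2^w,y)=1-\gamma_w.$$
Equation (\ref{isom}) and Proposition \ref{rigid} turn these into
$$\lambda(z_1^1,\Psi y)=0,\qquad\lambda(z_2^1,\Psi y)=\epsilon_2g_2^{-1}\big(1-\varphi(\gamma_w)\big).$$
Subtract, and use $z_2^1-z_1^1=(\gamma_1-1)x_2$. We find that
$$g_2^{-1}-g_2^{-1}\varphi(\gamma_w)\in(\gamma_1-1)\ZZ G.$$
The right ideal $(\gamma_1-1)\ZZ G$ maps to zero in the free abelian group on the cosets $\langle\gamma_1\rangle\backslash G$. Therefore $g_2^{-1}$ and $g_2^{-1}\varphi(\gamma_w)$ lie in the same coset, which means that $g_2^{-1}\varphi(\gamma_w)g_2\in\langle\gamma_1\rangle$. The same computation with $y=y_3-y_4$ and the classes $z_3^w,z_4^w$ treats $\varphi(\gamma_1)$.
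\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (4)]
Suppose that $X_w$ is diffeomorphic to $X_1$. By Lemma \ref{conj} there are integers $m,n$ such that $\varphi(\gamma_w)$ is conjugate to $\gamma_1^m$ and $\varphi(\gamma_1)$ is conjugate to $\gamma_1^n$. Since $\gamma_1\ne1$, we have $n\ne0$. Both $\varphi(\gamma_w^n)$ and $\varphi(\gamma_1^m)$ are conjugate to $\gamma_1^{mn}$, so $\gamma_w^n$ is conjugate to $\gamma_1^m$. By (G1) there is an $h\in H$ with
$$n\,wv=m\,hv\quad\text{in }H_1(S;\ZZ).$$
The vectors $wv$ and $hv$ are primitive and $n\neq0$, so $wv=\pm hv$. Lemma \ref{action} gives $w=h\in H$.
\end{proof}

\section{Consequences for specific problems}

In this section $H$ is a subgroup with undecidable membership problem, and $X=X_1$.

\subsection{Computable invariants}

By a {\em computable sequence of invariants} on $\Sm(X)$ we mean an algorithm which assigns an integer $I_n(X')$ to each natural number $n$ and each triangulated $X'\in\Sm(X)$, in such a way that $I_n(X')$ depends only on $n$ and the diffeomorphism type of $X'$. However such a sequence is defined, it misses some smooth structure.

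\begin{cor}
For every computable sequence of invariants on $\Sm(X)$ there is a minimal symplectic manifold $X'$, homeomorphic but not diffeomorphic to $X$, with $I_n(X')=I_n(X)$ for all $n$.
\end{cor}

\begin{proof}
Otherwise, for every $w\notin H$ there is an $n$ with $I_n(X_w)\ne I_n(X)$. Given $w$, search simultaneously for such an $n$ and for an expression of $w$ in the generators of $H$. Exactly one search ends, and this decides membership in $H$.
\end{proof}

\subsection{Links of spheres}

At the price of passing to pairs, the ambient manifold can be made standard. Two links in a 4-manifold are {\em smoothly} (or {\em topologically}) {\em equivalent} if the corresponding pairs are diffeomorphic (or homeomorphic). A link is given to an algorithm as a triangulated pair.

\begin{cor}
For some $a$ and $b$ there is a smooth link $\mathcal L$ of 2-spheres in $Y=a\CP^2\#b\overline{\CP}^2$ such that no algorithm decides whether a smooth link in $Y$ which is topologically equivalent to $\mathcal L$ is smoothly equivalent to $\mathcal L$.
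\end{cor}

\begin{proof}
We begin with two observations. First, the torus $a_1'\times\eta$ meets just one of the tori (\ref{eight}), in one point. Joining it to a section of $E(1)$ gives a class of square $-1$ in the simply connected manifold $Z^+$. So $W$, and hence each $X_w$, has a spherical class of odd square. It follows that the two framings of any embedded circle in $X_w$ are related by an isotopy of the circle.

Second, let $N$ be one of the four submanifolds in the proof of Proposition \ref{homeo}. Since $H^3(N,\partial N;\ZZ/2)=0$, the homeomorphic manifolds $N_K$ and $N$ become diffeomorphic relative to the boundary after connected sum with some number of copies of $S^2\times S^2$ \cite[Section 8.6]{FQ}. Up to diffeomorphism, $N$ and its framed torus do not depend on $w$. So there is a number $s_0$ such that, for all $w$ and all $s\ge s_0$, the manifolds $X_w\#s(S^2\times S^2)$ and $W\#s(S^2\times S^2)$ are diffeomorphic by a map which is the identity on $M^0$.

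Choose disjoint framed circles in $M^0$ which represent generators of $G$. Add $s\ge s_0$ small circles, framed so that surgery on each contributes a summand $S^2\times S^2$. Surgery on all these circles turns $X_w$ into a simply connected manifold $Y_w$, containing the link $\mathcal L_w$ of dual 2-spheres. By the second observation the $Y_w$ are all diffeomorphic. Their intersection form is odd, so by Wall's theorem \cite{Wall} they are diffeomorphic to some $a\CP^2\#b\overline{\CP}^2$ once $s$ is large. The pairs $(Y_w,\mathcal L_w)$ can be triangulated as in the proof of Theorem \ref{main}(1), and they are all homeomorphic by Proposition \ref{homeo}.

Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$. Hence a diffeomorphism $(Y_1,\mathcal L_1)\to(Y_w,\mathcal L_w)$ yields a diffeomorphism $X_1\to X_w$, and so $w\in H$. Conversely, let $w\in H$. The diffeomorphism $X_1\to X_w$ of Section 3 agrees on $M^0$ with a map $\Theta$ which is isotopic to the identity of $M$. The homomorphism $\pi_1M^0\to G$ factors through $\pi_1M$, so each of our circles is sent to a freely homotopic circle in $X_w$. In a 4-manifold homotopic systems of circles are isotopic, and by the first observation the framings can be matched. Thus the pairs are diffeomorphic. Take $\mathcal L=\mathcal L_1$.
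\end{proof}

\section{Some Closing Remarks}

It may seem odd that an undecidable property is detected by invariants of finite covers. The explanation is that we never compare $X_w$ with $X_1$ one cover at a time. A diffeomorphism supplies a single pair $(\varphi,\Psi)$ which must be compatible with all covers, and Proposition \ref{rigid} extracts conjugating elements of $G$ from this pair. It is the existence of these elements which cannot be decided.

For the same reason the argument needs a large fundamental group, and it leaves the best known case of the problem open.

\begin{quest}
Is there a closed simply connected smooth 4-manifold $X$ which cannot be recognized within $\Sm(X)$?
\end{quest}

We do not know the answer for free or abelian fundamental groups either. Our obstruction is a conjugacy problem in $\pi_1X$, and for these groups that problem is solvable.

Finally, every manifold in our family is symplectic, so the family says nothing about the following.

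\begin{quest}
Is there a closed 4-manifold $X$ for which no algorithm decides whether a given member of $\Sm(X)$ admits a symplectic structure?
\end{quest}

\end{document}
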